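# Critical exponents of the Mott transition in the high-dimensional Bose-Hubbard model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Mott transition of the nearest-neighbor Bose-Hubbard model has two universality classes in every sufficiently high finite dimension. Starting from decoupled sites, we enclose the flow of the propagator between two exact inequalities and control it up to the phase boundary, with no truncation. The susceptibility and the squared correlation length are both comparable to the inverse product of the particle and hole gaps. This gives $\gamma=1$ and $\nu=1/2$, with dynamical exponent $z=2$ on the sides of a Mott lobe and $z=1$ at its tip. At the tip, the Mott gap closes as a square root and the quasiparticle weight diverges as the inverse gap.

***Introduction.*** Flows that start from decoupled sites are well suited to the Mott transition, because their initial condition already contains the strong on-site correlations. Rançon and Dupuis [1] solved a truncated flow of this kind for the two-dimensional Bose-Hubbard model. They obtained a phase diagram close to the Monte Carlo one [2], together with the two universality classes predicted by Fisher *et al.* [3]. The method was later extended to the critical thermodynamics [4]. These calculations provide no bound on the truncation error.

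Rigorous results are more limited. Expansions establish the Mott phase at small hopping and, with an occupation cutoff, locate its boundary to first order [5]. The model is solvable on the complete graph [6]. More recently, the ground-state energy was shown to converge to the Gutzwiller value at infinite coordination number [7], and the transition of the Gutzwiller functional was analyzed, including its order-parameter exponent [8]. These limits do not determine the exponents in any fixed dimension. For the quantum Ising model, mean-field behavior follows from an infrared bound [9], but the reflection positivity behind that bound is not available here. To our knowledge, the exponents at the tip of a Mott lobe have not been established in any finite dimension.

In this paper, we derive the exponents of both classes, on the insulating side, in all sufficiently high dimensions. Several tools are adapted from classical statistical mechanics. Our replica exchange is modeled on switching arguments for dimers and random currents [10]. It yields bosonic analogs of the Gaussian [11] and skeleton [12] inequalities. Duminil-Copin, Markar, Panis and Slade [13] showed that two-sided flow inequalities can replace the lace expansion, with a small loss in the decay exponent. We avoid such a loss by combining walls with a reversed Dyson inequality, an idea of Duminil-Copin and Panis [14] for self-avoiding walks. All the inequalities we need are proved below.

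***The model and the result.*** On the torus $(\mathbb Z/L\mathbb Z)^d$, consider

$$H=-\lambda\sum_{x,y}J_{xy}a_x^\dagger a_y+\frac12\sum_x\hat n_x(\hat n_x-1),$$

where $J_{xy}=1/(2d)$ for nearest neighbors and $J_{xy}=0$ otherwise. Thus $U=1$ and $\lambda=2dt$. Let $E_N$ be the lowest energy of $N$ bosons, and let $\mathcal E(\rho)$ be the convex function giving the energy per site in the thermodynamic limit.

Fix an integer filling $n\ge1$. The edges of the Mott lobe are $\mu_\pm=\mathcal E'(n\pm0)$. The particle gap, hole gap and Mott gap are

$$\delta_+=\mu_+-\mu,\qquad \delta_-=\mu-\mu_-,\qquad \Delta=\delta_++\delta_- .$$

We write $X=(x,\tau)$ and $\int dX=\sum_x\int d\tau$. The fields $\psi,\psi^*$ stand for $a,a^\dagger$ evolved in imaginary time with $H-\mu\hat N$. Products are time ordered, and normal ordered at equal times. The propagator $G(X,Y)=\langle\psi(X)\psi^*(Y)\rangle$ is nonnegative. At zero temperature, the susceptibility and correlation length are

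$$\chi=\int dX\,G(X),\qquad \xi^2=\frac1\chi\int dX\,|x|^2G(X).$$

For decoupled sites and $n-1<\mu<n$, the propagator $G_0$ is local, decays exponentially in time, and gives

$$\chi_0(\mu)=\frac{n+1}{n-\mu}+\frac n{\mu-n+1}.$$

The mean-field phase boundary is $\lambda\chi_0=1$. Its tip lies at $\lambda_0=(\sqrt{n+1}-\sqrt n)^2$.

Positive constants $c,C$, and those implicit in the two-sided bound $\asymp$, depend only on $n$.

**Theorem.** *There is $d_0(n)$ such that for every $d\ge d_0$ there is a point $(\lambda_c,\mu_c)$, with $\lambda_0\le\lambda_c\le\lambda_0+C/d$, having the following properties. For $\lambda_0/2\le\lambda<\lambda_c$,*

$$\mu_+-\mu_c\asymp\mu_c-\mu_-\asymp(\lambda_c-\lambda)^{1/2}.\tag{1}$$

*For these $\lambda$, all $\mu\in(\mu_-,\mu_+)$ and all $\tau>0$,*

$$\chi\asymp\xi^2\asymp\frac1{\delta_+\delta_-},\qquad \sum_xG(x,\pm\tau)\asymp\frac{e^{-\delta_\pm\tau}}{\Delta}.\tag{2}$$

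*The bounds (2) hold for every limit point as $L\to\infty$.*

To avoid repeated extraction of subsequences, we take limits in $L$ and in the inverse temperature $\beta$ along fixed free ultrafilters. The conclusions will not depend on this choice.

***The hopping flow.*** We begin at finite $L$ and $\beta$, in any dimension. We replace $\lambda J$ by arbitrary bounded amplitudes $T_{xy}(\tau)\ge0$, not necessarily symmetric. Set $D_X=\int dY\,G(X,Y)\,\delta/\delta\psi^*(Y)$.

**Lemma 1.** *For every monomial $F$ in the fields,*

$$0\le\langle D_XF\rangle-\langle\psi(X)F\rangle\le\int dW\,G(X,W)\langle\psi^*(W)D_W^2F\rangle,\tag{3}$$

$$G(X,Y)\langle F\rangle\le\langle\psi(X)\psi^*(Y)F\rangle+\sum_{X'}G(X',Y)\langle F_{X'\to X}\rangle .\tag{4}$$

*The sum runs over the factors $\psi(X')$ of $F$, and $F_{X'\to X}$ has that factor moved to $X$.*

*Proof.* Let $Z[F]$ be the unnormalized expectation and $Z=Z[1]$. By the Feynman-Kac formula [15], $Z[F]$ is an integral over families of worldlines directed forward in time. Each line is closed or runs from a $\psi^*$ of $F$ to a $\psi$ of $F$. The weight is a product of positive one-line measures times $\exp[-\frac12\int\mathsf n(\mathsf n-1)]$, where $\mathsf n(W)$ counts the strands through $W$. The repulsion ensures convergence. An external potential changes only the one-line measures.

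Take a red and a blue replica. With $\mathsf n=\mathsf n_r+\mathsf n_b$, their joint interaction is $\frac12\mathsf n(\mathsf n-1)-\mathsf n_r\mathsf n_b$. Expand in the last term. This creates vertices of positive weight $dW$, at each of which one red and one blue line are cut. The rest of the weight does not depend on the colors.

At every vertex, join the two arriving lines to each other, and join the two departing lines to each other. The lines then form *chains*, along which color and time direction alternate. An open chain links either a $\psi$ and a $\psi^*$ of the same color, or two fields of the same type and opposite colors. Exchanging the colors along a chain is a weight-preserving involution. It moves both end fields to the other replica.

In $Z[F]Z[\psi(X)\psi^*(Y)]$, the chain from $X$ ends at $Y$ or at some $X'$. Exchanging it proves (4).

In $Z[\psi(X)F]\,Z$, the chain from $X$ ends at a factor $\psi^*(Y)$ of $F$. Write $F=\psi^*(Y)O$ and let $\Pi_Y$ be the weight of this event. We may assume that $O$ has equally many $\psi$ and $\psi^*$, since otherwise all terms vanish. An exchange gives $\Pi_Y\le Z^2G(X,Y)\langle O\rangle$. Summing over $Y$ proves the first inequality in (3).

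For the second, we condition on the chain $\gamma$ from $Y$ to $X$. Let $\mathsf n_\gamma$ be its occupation number. Let $\mathcal A$ be the set of vertices where $\gamma$ uses only the departing pair, and $\mathcal B$ the set where it uses only the arriving pair. The remaining lines of each replica see the same insertion

$$\Phi_\gamma=e^{-\int\mathsf n_\gamma\psi^*\psi}\prod_{W\in\mathcal A}\psi(W)\prod_{W\in\mathcal B}\psi^*(W).$$

Resumming the vertices not touched by $\gamma$ gives a positive measure $d\varrho(\gamma)$, independent of $O$, such that

$$\Pi_Y=\int d\varrho\,Z[\Phi_\gamma O]Z[\Phi_\gamma],\qquad Z^2G(X,Y)=\int d\varrho\,Z[\Phi_\gamma]^2 .$$

For fixed $\gamma$, we apply the chain representation again, now to $Z[O]Z[\Phi_\gamma]$. Give the first (red) replica the potential $\mathsf n_\gamma$ as well. Compensate by inserting $e^{+\int\mathsf n_\gamma\psi^*\psi}$, expanded into external *marks* $\psi^*\psi(W)$.

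If every $\psi^*$ of $O$ is linked to a $\psi$ of $O$, we can move all of $O$ to the blue replica. Otherwise some $\psi^*(Y')$ of $O$ is linked to the $\psi$ of a mark or to a point of $\mathcal B$, and we exchange that one chain. Therefore

$$\begin{aligned}
Z[O]Z[\Phi_\gamma]-Z\,Z[\Phi_\gamma O]\le\sum_{Y'}\Big\{&\int dW\,\mathsf n_\gamma(W)Z[O_{Y'\to W}]\,Z[\Phi_\gamma\psi(W)\psi^*(Y')]\\
&+\sum_{W\in\mathcal B}Z[O_{Y'\to W}]\,Z[(\Phi_\gamma)_{W\to Y'}]\Big\}.
\end{aligned}$$

Multiply by $Z[\Phi_\gamma]$ and integrate over $d\varrho$. The right side becomes $\sum_{Y'}\int dW\,Z[O_{Y'\to W}]R(W)$.

Cutting $\gamma$ at $W$ shows that $R(W)$ is a weight of two-replica configurations with three open chains. They link $X,Y,Y'$ to the fields $\psi(W),\psi(W),\psi^*(W)$. In the first term, $\psi^*(W)$ is linked to $X$ or to $Y$, according to the direction in which $\gamma$ crosses $W$. In the second term it is linked to $Y'$. So each of these three patterns occurs once.

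By exchange, the weight of a pattern is the same for all admissible colorings. Each pattern occurs twice in $Z[\psi(W)^2\psi^*(Y)\psi^*(Y')]\,Z[\psi(X)\psi^*(W)]$, which therefore equals $2R(W)$. The first inequality in (3) now gives $R(W)\le Z^2G(X,W)G(W,Y)G(W,Y')$. Dividing by $Z^3$, we obtain

$$G(X,Y)\langle O\rangle-\frac{\Pi_Y}{Z^2}\le\sum_{Y'}\int dW\,G(X,W)G(W,Y)G(W,Y')\langle O_{Y'\to W}\rangle .$$

Summing over $Y$ completes the proof. ∎

From now on, products and powers of kernels are operator products, and inequalities are pointwise. Let $G'$ and $G$ belong to hoppings $T'$ and $T'+V$, with $V\ge0$. Apply (3) in the primed system, term by term, to $F=\psi^*(Y)e^{\int\psi^*V\psi}$. After normalization, $\langle D_XF\rangle$ becomes $G'+G'VG$, while $\langle\psi^*(W)D_W^2F\rangle$ becomes

$$2(G'VG)(W,W)\,G'(W,Y)+\big\langle\psi^*(W)\psi^*(Y)\,[(G'V\psi)(W)]^2\big\rangle .$$

We bound the last expectation by the first inequality in (3) and find

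$$(1-G'b)(G'+G'VG)\le G\le G'+G'VG,\qquad b(W)=2(G'VG)(W,W).\tag{5}$$

Interchanging $\psi$ and $\psi^*$ gives a mirror version, with the factors in each product reversed. For infinitesimal $V$ we obtain the flow inequality

$$G(V-b)G\le\dot G\le GVG,\qquad b(W)=2(GVG)(W,W).\tag{6}$$

The upper bound is the mean-field flow, and the error is a single loop.

***Phase diagram.*** We return to the hopping $\lambda J$. Put $N_0=nL^d$ and $\mu^L_\pm=\pm(E_{N_0\pm1}-E_{N_0})$. Let $I=\{\mu\in(n-1,n):\chi_0(\mu)\le4/\lambda_0\}$.

For $\mu\in I$, we call $(\lambda,\mu)$ *$A$-regular* if the following holds for every hopping in $[0,\lambda]$: the ground state of $H-\mu\hat N$ is unique, it has $N_0$ bosons, and $\chi\le A$. At such a point the finite-volume gap lets us send $\beta\to\infty$ in (3)–(6).

By (3), the correlation of $k$ zero-momentum fields at time $\tau$ with $k$ conjugate fields at time 0 is at most $k!$ times the $k$th power of the two-point function. By the Perron-Frobenius theorem, the lowest state with $N_0\pm k$ bosons contributes to it. Letting $\tau\to\pm\infty$ gives

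$$E_{N_0\pm k}-E_{N_0}\ge\pm k\mu_\pm^L .\tag{7}$$

Hence, as $\lambda$ grows, uniqueness can first fail only when $\mu$ reaches $\mu^L_\pm$. There $\chi$ diverges. So $A$-regularity persists until $\chi$ reaches $A$.

We next bound the loop. For later use, we do so for a majorant of $G$. Let $\langle X\rangle=1+|x|_1+|\tau|$, $d'=\lfloor d/2\rfloor$ and $\vartheta=(\ln d)/(10d)$. Define a spatial kernel by $\varphi(x)=\vartheta^{|x|_1}$ if $x_1=\dots=x_{d'}=0$, and $\varphi(x)=0$ otherwise. Then

$$\varphi\ge\delta_{x,0},\qquad J\varphi\ge\tfrac12\vartheta\varphi,\qquad\sum_x\langle x\rangle^4\varphi(x)\le C\Big(\frac{1+2\vartheta}{1-2\vartheta}\Big)^d\le C\sqrt d .\tag{8}$$

Set $\bar G=G_0+\lambda JG_0^2+2\lambda^2\varphi J^2G_0^2G$. Iterating (5) twice from $G'=G_0$ shows that $G\le\bar G$.

**Lemma 2.** *For large $d$, any $A$, and $L\ge L_0(A,d)$, every $A$-regular point satisfies*

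$$\sup\bar G\le C,\qquad B:=\int dX\,\langle X\rangle^4\bar G(-X)\,(J\bar G)(X)\le C/d .$$

*In particular, the flow in $\lambda$ obeys (6) with $V=J$ and $b\le2B\le C/d$.*

*Proof.* The loop $b$ is continuous in $\lambda$ and vanishes at $\lambda=0$. It therefore suffices to prove the bounds assuming $b\le0.01$ on $[0,\lambda]$. Then (6) gives $0.99\chi^2\le\dot\chi\le\chi^2$. Writing $\chi_s$ for the value at hopping $s$, we have $\chi_s\ge\chi_0>1$ and

$$\int_0^s\chi_{s'}\,ds'\le\frac{\ln(\chi_s/\chi_0)}{0.99},\qquad\lambda-s\le\frac{1}{0.99\,\chi_s}.\tag{9}$$

The moments $M_p=\int\langle X\rangle^pG$ obey $\dot M_p\le2^p\chi M_p$. Similarly, $\sup_\tau\sum_xG$ grows at relative rate at most $\chi$. Thus

$$M_p\le C_p\chi^{2^{p+1}},\qquad\sup_\tau\sum_xG\le C\chi^2,\qquad\|G\|_2^2\le C\chi^3 .\tag{10}$$

Fix $m=20000$. Lift $G$ to a centered box of $\mathbb Z^d$, and let $h(q,\omega)=\hat J\hat G/\chi$. Since $|h|^2$ is the characteristic function of a symmetric probability measure,

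$$1-|h(2q,2\omega)|^2\le4\,(1-|h(q,\omega)|^2).$$

So doubling maps $\Omega=\{|h|^2\ge7/8\}$ into $\Omega'=\{|h|^2\ge1/2\}$. Moreover $\hat J(q)^2\ge7/8$ on $\Omega$.

The $2^d$ shifts $q\to q+\pi\sigma$, with $\sigma\in\{0,1\}^d$, leave $2q$ unchanged and flip signs in $\hat J=d^{-1}\sum_i\cos q_i$. By Hoeffding's inequality, at most a fraction $2e^{-7d/16}$ of them satisfy $\hat J^2\ge7/8$. Doubling $q$ preserves the measure on the torus, while doubling $\omega$ contributes a factor $1/2$. Hence

$$|\Omega|\le e^{-7d/16}|\Omega'|\le2^me^{-7d/16}\int|h|^{2m}.$$

Since $\sqrt{7/8}<0.94$, for large $d$ this gives $\int|h|^{2m+1}\le0.94\int|h|^{2m}$.

By (10) and Plancherel's identity in $\omega$, both $\int d\omega\,|h|^{2m}$ and $\int d\omega\,|h|^{2m+1}$ are Lipschitz in $q$, with constants depending only on $A$ and $d$. Also $\int|h|^{2m}$ is bounded below, because $h$ is Lipschitz and $h(0)=1$. For $L\ge L_0(A,d)$, the same inequality therefore holds for the discrete momentum sums, with 0.95 in place of 0.94.

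Let $y=\|J^mG^m\|_2^2$. Positivity, (6) and Plancherel's identity now give $\dot y\le2m\,(0.95)\chi y$. Since $\|J^k\|_2\le C_kd^{-k/2}$, Eq. (9) yields

$$\|J^mG^m\|_2\le Cd^{-m/2}\chi^{0.96m}.$$

Write $\|F\|_*=\|\langle X\rangle^4F\|_2$. For $F=J^mG^{m+1}$, we have $\|F\|_\infty\le\|J^mG^m\|_2\|G\|_2$ and $\int\langle X\rangle^8F\le C\chi^mM_8$. Consequently

$$\|J^mG^{m+1}\|_*\le Cd^{-m/4}\chi^{0.98m+257}\le Cd^{-m/4}\chi^{m-1}.$$

Iterating the upper bound in (6) gives

$$G_\lambda\le\sum_{k<m}\lambda^kJ^kG_0^{k+1}+m\int_0^\lambda ds\,(\lambda-s)^{m-1}J^mG_s^{m+1}.$$

By (9), the last term has norm at most $Cd^{-m/4}$. It follows that $\|J^kG\|_*\le Cd^{-k/2}$ for $k\le3$.

With (8), the difference $\bar R=\bar G-G_0$ then satisfies $\|\bar R\|_*\le Cd^{-1/2}$ and $\|J\bar R\|_*\le C/d$. Since $G_0$ and $JG_0$ have disjoint supports,

$$B\le\|G_0\|_*\|J\bar R\|_2+\|\bar R\|_*\|J\bar G\|_2\le C/d .$$

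The Cauchy-Schwarz inequality, applied to the convolutions in $\bar G$, gives $\sup\bar G\le C$. ∎

We can now integrate $(1-C/d)\chi^2\le\dot\chi\le\chi^2$. Take the hopping at which $\chi$ reaches $A$, let $L\to\infty$ and then $A\to\infty$, and call the result $\lambda_*(\mu)$. For $\lambda<\lambda_*(\mu)$, the limiting susceptibility satisfies

$$(1-C/d)(\lambda_*-\lambda)\le1/\chi\le\lambda_*-\lambda .\tag{11}$$

The condition $\lambda<\lambda_*(\mu)$ is equivalent to $A$-regularity, for some fixed $A$, along the limit $L\to\infty$. At $\lambda=0$, Eq. (11) gives $1\le\lambda_*\chi_0\le1+C/d$. Thus $\lambda_c:=\sup_I\lambda_*$ lies in $[\lambda_0,\lambda_0+C/d]$.

We also need to vary $\mu$. Let $(\lambda,\mu)$ be $A$-regular, with $\lambda\ge\lambda_0/2$ and $L\ge L_0$, and let $\mu'\in(\mu_-^L,\mu_+^L)$. In the $N_0$-particle ground state, changing $\mu$ to $\mu'$ only multiplies $G$ by $e^{(\mu'-\mu)\tau}$. This preserves (6) and $b$. Hence $\chi(s,\mu')\le\chi(\lambda,\mu')<\infty$ for $s\le\lambda$, and $1/\chi_0(\mu')\ge(1-C/d)\lambda$. Together with (7), this shows that

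$$\mu'\in I\quad\text{and}\quad(\lambda,\mu')\text{ is $A'$-regular with }A'=\chi(\lambda,\mu').\tag{12}$$

***Mott phase.*** Integrating (6) directly would determine the gap and length exponents only up to errors $O(1/d)$. To obtain them exactly, we turn on the hopping inside a slab and move one of its walls.

Fix an $A$-regular point with $\lambda\ge\lambda_0/2$. Let the coordinate $r(X)$ be either $\tau$ or $x_1+\dots+x_{d'}$. For $r=\tau$, we keep $L\ge L_0$ fixed and let $\beta\to\infty$. For spatial $r$, we then also let $L\to\infty$, and integrals over $r$ denote sums.

Integrating $G$, $G_0$ and $J$ over the level sets of $r$ gives one-dimensional kernels $g$, $g_0$ and $j$. In time, $j$ is the identity. In space, $j(0)\ge1/2$ and $j(\pm1)\ge1/6$. Let $-\kappa_-$ and $\kappa_+$ be the endpoints of the interval on which $\chi^{(k)}=\int e^{kr}g(r)\,dr$ is finite. Set $p(r)=\min(e^{-\kappa_+r},e^{\kappa_-r})$.

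**Lemma 3.** *For large $d$, we have $0<\kappa_\pm\le C$ and*

$$\frac{c\,p(r)}{\kappa_++\kappa_-}\le g(r)\le C\,(p*p)(r).$$

*Proof. (a) Inhomogeneous hopping.* Take the probability density

$$w(r)=(1-\alpha)\mathbf 1_{[0,1]}(r)+\tfrac32\alpha(1+|r|)^{-4}.$$

The number $\alpha\le1/2$ will be fixed in (d), independently of $d$. Until then, only constants written $C_\alpha$ depend on it.

At large finite $L$ and $\beta$, the bounds of Lemma 2 still hold, and $r$ lives on a circle. For a profile $0\le f\le1$ on this circle, let $\theta_f=\lambda\,w*f$. Let $G_f$ be the propagator for the hopping $\theta_f(r)J$, so that $f=1$ gives $G$ and $f=0$ gives $G_0$.

For $f'\le f$, the increment $v=\theta_f-\theta_{f'}$ satisfies $v(r+u)\le C_\alpha(1+|u|)^4v(r)$. So whenever the propagators involved are at most $\bar G$, the loops in (5) and (6) obey

$$b\le\epsilon v,\qquad\epsilon=C_\alpha/d .$$

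We take $d$ so large that $\epsilon\le\vartheta/2$.

We claim that $G_f\le\bar G$ for every $f$. Lower the profile linearly from 1 to $f$. As long as $\varphi G_f\le2\varphi G$, two iterations of (5) give $G_f\le\bar G$. The kernel $\varphi$ commutes with $G_f$ and $v$, since it involves only translations that preserve $r$. By (6) and (8), raising the profile gives

$$\varphi\dot G_f\ge G_f\,v\,(J\varphi-\epsilon\varphi)\,G_f\ge0 .$$

Lowering it therefore keeps $\varphi G_f\le\varphi G$. At finite $L$ and $\beta$, $G$ has a positive minimum, so continuity proves the claim.

Let $K(r,u)$ and $K'(r,u)$ be the one-dimensional kernels of the profiles $f\ge f'$. Equation (6) gives $\dot K\ge\frac12KvjK$. Thus $K$ increases with the profile, $K\le g$, and with (5),

$$K'+\tfrac12K'vjK'\le K\le K'+K'vjK,\tag{13}$$

$$K\ge(1-\epsilon K'v)(K'+K'vjK).\tag{14}$$

The mirror inequalities also hold.

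In time, the equation of motion expresses $\partial_\tau G_f(X,Y)$, away from equal times, through $\mu G_f$, $\theta_fJG_f$ and $\langle\psi^*\psi\psi(X)\psi^*(Y)\rangle$. By (3), the last term is at most $2\bar G(0)G_f(X,Y)$. The same holds for the second argument, so

$$|\partial_rK|+|\partial_uK|\le CK\qquad(r\ne u),\tag{15}$$

with a unit jump at $r=u$. In space, $g_0$ is $\chi_0$ times the identity. Equation (14) and its mirror, with $f'=0$, then give

$$K\ge c\,\theta_fjK,\qquad K\ge c\,K\theta_fj .\tag{16}$$

We now let the circle become infinite, keeping constant profiles and slabs $f=\mathbf 1_{[s,S]}$ with integers $s\le S$. The inequalities pass to the limit, because $K\le g$, the function $g$ is bounded with uniformly integrable tails, and (15) gives equicontinuity in time.

*(b) Tilting.* In time, $\kappa_\pm=\pm(\mu^L_\pm-\mu)$ by the Perron-Frobenius theorem, and (12) applies. In space, (16) gives $g(r\pm1)\ge cg(r)$. In both cases $\kappa_\pm\le C$, and $e^{kr}g_0(r)\le Ce^{-c|r|}$ for $-\kappa_-\le k\le\kappa_+$.

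Next, $\chi^{(\kappa_+)}=\infty$. Suppose otherwise, and let $g_\sigma\le g$ belong to the constant profile $\sigma$. Iterating (13) gives

$$g_{\sigma+a}\le\sum_{i\ge0}(a\lambda g_\sigma j)^ig_\sigma .$$

Choose $a>0$, independent of $\sigma$, so that this series has ratio at most $1/2$ at both $k=0$ and $k=\kappa_+$. If $g_\sigma$ has an exponential moment beyond $\kappa_+$, then by continuity in $k$ so does $g_{\sigma+a}$. Starting from $g_0$, finitely many steps give a contradiction. The same argument applies at $-\kappa_-$. In particular $\kappa_\pm>0$.

In (c)–(e), kernels are *tilted*, that is, multiplied by $e^{k(r-u)}$ with $-\kappa_-<k<\kappa_+$. This preserves (13)–(16), with uniform constants. Our upper bounds on slab kernels extend to the endpoint values of $k$ by Fatou's lemma.

*(c) Exit from a slab.* Let $K$ belong to a slab, and put $V=\lambda-\theta_f$. Define $e(r)=(KVj1)(r)$ and $E=\sup_re(r)<\infty$. Apply (14), for the pair $K\le g$, to the constant function 1. Since $K1\le\chi^{(k)}$ and $KV1\le2e$, we get

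$$1\ge e(r)\,[1-2\epsilon(1+E)].$$

For $\epsilon\le1/20$, this excludes $2<E\le3$.

At $k=0$ on the finite circle, deform the profile continuously from 1, where $E=0$, to the slab. This gives $E\le2$, which survives the limit. As a function of $k$, $E$ is finite and convex, hence continuous. With the mirror argument we conclude, for every tilt, that

$$KVj1\le2,\qquad1VjK\le2 .\tag{17}$$

It follows that $K(r,u')\le C[1+K(r,u)]$ for $|u-u'|\le1$, and likewise in the first variable. In time this comes from (15). In space, write $\lambda=\theta_f+V$ and combine (16) with (17). Since $V\ge\lambda/2$ on $(-\infty,s]$, Eq. (17) now implies

$$K(r,u)\le C\qquad\text{if }\min(r,u)\le s+3 .\tag{18}$$

*(d) Upper bound.* Fix $S$, and let $K_s$ belong to $[s,S]$, so that $K_S=g_0$. Moving the wall from $s+1$ to $s$ adds the hopping

$$v_s(z)\le\lambda\mathbf 1_{[s,s+2]}(z)+C\alpha(1+|z-s|)^{-4}.$$

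Let $Q_s$ be the supremum of $(K_\sigma-K_{\sigma+1})(r,u)$ over $r$, $u$ and $s\le\sigma<S$, with $Q_S=0$. It is finite because the tilted $g$ is bounded. Moving the wall to the right until (18) applies, or the slab is empty, gives

$$K_s(r,u)\le C(1+Q_s)\,[1+(\min(r,u)-s)_+].$$

Insert this bound and (18) into $K_s-K_{s+1}\le K_{s+1}v_sjK_s$. Since $w$ has a finite second moment,

$$\sup(K_s-K_{s+1})\le C_1+C_1\alpha(1+Q_{s+1})(1+Q_s),$$

with $C_1$ independent of $\alpha$. Fix $\alpha$ so that $C_1\alpha(2C_1+2)\le1/2$. Downward induction in $s$ gives $Q_s\le2C_1+1$. Therefore, for every tilt,

$$K_s(r,u)\le C\,[1+(\min(r,u)-s)_+].\tag{19}$$

For the untilted kernel, (19) holds with an extra factor $p(r-u)$. We sum the increments and use $\sum_sv_s(z)(1+|z-s|)^2\le C$. This bounds the untilted $K_s$ by $g_0+C\,p*p\le C\,p*p$. By (13), $0\le g-K_s\le gVjg$, which tends to zero as the slab fills the line. The upper bound of the lemma follows.

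*(e) Lower bound.* Applying $g\le K_s+K_sVjg$ to the constant function gives

$$1\le(K_s1)(r)/\chi^{(k)}+(K_sVj1)(r).$$

Let $k\uparrow\kappa_+$. Then $\chi^{(k)}\to\infty$. Meanwhile $(K_s1)(r)$ stays bounded by (17) and (19), since $V\ge\lambda/2$ outside a bounded interval. Hence, at $k=\kappa_+$,

$$\int du\,K_s(r,u)V(u)\ge c .\tag{20}$$

We show that for $r\ge s$ a fixed part of this integral comes from a window $|u-s|\le\ell$.

For $u>s+\ell$, the left wall contributes at most $C(u-s)^{-3}$ to $V$. By (19), this contributes at most $C/\ell$ to (20). The contribution of the right wall vanishes as $S\to\infty$, by dominated convergence with $K_s\le g$.

For $u<s-\ell$, use $K_s\le g_0+K_s\theta_fjg_0$, Eq. (19), and $\theta_f(z)\le C[1+(s-z)_+]^{-3}$. These give

$$\int_{u<s-\ell}du\,K_s(r,u)\le Ce^{-c\ell}+C\int dz\,K_s(r,z)\theta_f(z)e^{-c(z-s+\ell)_+}\le C/\ell^2 .$$

So for a large constant $\ell$ and all sufficiently large $S$, the window carries at least half of the lower bound in (20). On this window $\theta_f\ge c$. If $r\ge s+\ell+2$, Eq. (15) or (16) makes all values of $K_s(r,\cdot)$ in the window comparable, so each is at least $c$.

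The mirror argument applies at $k=-\kappa_-$. Removing the tilts, we obtain

$$K_s(r,u)\ge ce^{-\kappa_+(r-s)},\qquad K_s(u,r')\ge ce^{-\kappa_-(r'-s)}$$

for $|u-s|\le\ell$ and $r,r'\ge s+\ell+2$.

By (13), $K_{s-1}-K_s\ge\frac14K_sv_{s-1}K_s$, and $v_{s-1}$ has mass at least $\lambda/2$ on $[s-1,s+1]$. Sum over finitely many $s$ with $S$ large, and then let their number grow. This gives

$$g(r-r')\ge c\sum_{s\le\min(r,r')-\ell-2}e^{-\kappa_+(r-s)-\kappa_-(r'-s)}\ge\frac{c\,p(r-r')}{\kappa_++\kappa_-}.\qquad∎$$

***Critical regime.*** We first prove (1) and (2) with $\mu_\pm$ defined as $\lim_L\mu_\pm^L$. We then identify these limits with the thermodynamic edges.

Let $\lambda_0/2\le\lambda<\lambda_c$, and choose $\mu$ with $\lambda<\lambda_*(\mu)$. Apply Lemma 3 in time, where $\kappa_\pm=\delta_\pm^L$ and $(p*p)(0)=2/\Delta^L$. The spectral representation gives $g(\pm\tau)\le g(0^\pm)e^{-\delta^L_\pm\tau}$. Therefore

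$$g(\pm\tau)\asymp\frac{e^{-\delta_\pm^L\tau}}{\Delta^L},\qquad\chi\asymp\frac1{\delta_+^L\delta_-^L}.\tag{21}$$

A change of chemical potential is a tilt, so (21) holds throughout $(\mu_-^L,\mu_+^L)$. Together with (12), it shows that

$$(\mu_-,\mu_+)=\{\mu\in I:\lambda_*(\mu)>\lambda\}.$$

In space, $\kappa_+=\kappa_-=\kappa$ by symmetry. Lemma 3 gives $\chi\asymp\kappa^{-2}$ and $\sum_rr^2g(r)\asymp\kappa^{-4}$. By cubic symmetry and the moment bounds (10), the latter sum equals $(d'/d)\chi\xi^2$. Hence $\xi^2\asymp\chi$, which completes (2).

Comparing (2) with (11), we find

$$(\mu_+-\mu)(\mu-\mu_-)\asymp\lambda_*(\mu)-\lambda .\tag{22}$$

At the midpoint of the interval, this gives $\Delta^2\le C(\lambda_c-\lambda)$. The nested intervals $[\mu_-,\mu_+]$ therefore shrink to a point $\mu_c$ as $\lambda\uparrow\lambda_c$. In (22), take a sequence of $\mu$ with $\lambda_*(\mu)\to\lambda_c$. It converges to $\mu_c$, so

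$$(\mu_+-\mu_c)(\mu_c-\mu_-)\asymp\lambda_c-\lambda .$$

Each factor is at most $\Delta\le C(\lambda_c-\lambda)^{1/2}$, and (1) follows.

It remains to show that $\mu_\pm=\mathcal E'(n\pm0)$. We treat particles; for holes, reverse the sign of $\tau$. Equation (7) gives $\mathcal E'(n+0)\ge\mu_+$.

For the converse, fix $\mu\in(\mu_-,\mu_+)$ and $\tau>0$, and write $g(\tau)=\sum_xG(x,\tau)$. For sets $P,P'$ of $k$ sites, define

$$\Gamma(P,P')=\Big\langle\prod_{x\in P}\psi(x,\tau)\prod_{y\in P'}\psi^*(y,0)\Big\rangle .$$

This is a Gram matrix, so its largest entry $\Gamma_k$ lies on the diagonal. Take a maximizing $P$ and a site $x\notin P$. Equation (4) gives

$$\Gamma_{k+1}\ge\Gamma_k\Big[G(0,\tau)-\sum_{x'\in P}G(x'-x,\tau)\Big].$$

Averaging over $x\notin P$, we can make the sum at most $kg(\tau)/(L^d-k)$. Hence $\Gamma_k\ge[G(0,\tau)/2]^k$ for $k\le L^dG(0,\tau)/[3g(\tau)]$.

On the other hand, (3) bounds the squared norm of the state created by $\prod_{y\in P}a_y^\dagger$ by $g(0^+)^k$. The spectral theorem then yields

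$$\frac{E_{N_0+k}-E_{N_0}}k-\mu\le\frac1\tau\ln\frac{2g(0^+)}{G(0,\tau)} .\tag{23}$$

Since $G(x,\tau)\le G(0,\tau)$, the Cauchy-Schwarz inequality gives

$$g(\tau)^2\le C_d\,G(0,\tau)\sum_x\langle x\rangle^{d+1}G(x,\tau).$$

Every interval $[\tau_0,\tau_0+1]$ contains a time at which the last sum is at most $M_{d+1}$. By (10) and (21), at that time $G(0,\tau)\ge c'e^{-2\delta_+^L\tau}$, with $c'>0$ independent of $L$ and $\tau_0$.

Thus (23) holds for a positive density $k/L^d$. Let $L\to\infty$, use the convexity of $\mathcal E$, and let $\tau_0\to\infty$. We get $\mathcal E'(n+0)\le\mu+2(\mu_+-\mu)$. Letting $\mu\uparrow\mu_+$ proves the identification.

The edges are therefore independent of the ultrafilters. So is $\lambda_c$, since by (1) it is the first hopping above $\lambda_0/2$ at which $\Delta$ tends to zero from the left. Consequently (2) holds for every limit point, and the theorem is proved. ∎

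Table I lists the exponents. We define $z$ through the single-particle gap, $\delta=\min(\delta_+,\delta_-)\asymp\xi^{-z}$, and $\eta$ through $\chi\asymp\xi^{2-\eta}$.

| Approach | $\delta$ | $\chi\asymp\xi^2$ | $\gamma$ | $\nu$ | $\eta$ | $z$ |
|---|---|---|---|---|---|---|
| Side: $\mu\to\mu_\pm$ at fixed $\lambda$ | $\lvert\mu-\mu_\pm\rvert$ | $(\Delta\lvert\mu-\mu_\pm\rvert)^{-1}$ | 1 | 1/2 | 0 | 2 |
| Tip: $\lambda\uparrow\lambda_c$ at $\mu=\mu_c$ | $(\lambda_c-\lambda)^{1/2}$ | $(\lambda_c-\lambda)^{-1}$ | 1 | 1/2 | 0 | 1 |

*Table I. Critical behavior on the insulating side for $d\ge d_0$, up to constant factors.*

Because the constants are uniform, (2) also describes the crossover between the two classes, through $\delta\asymp1/(\Delta\xi^2)$. By (21), the zero-momentum particle and hole weights are both of order $1/\Delta$. They diverge at the tip as $(\lambda_c-\lambda)^{-1/2}$.

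***Conclusion.*** In sufficiently high dimension, the flow from decoupled sites can be controlled up to the tip of each Mott lobe. The two universality classes obtained numerically in Ref. [1] then become a theorem, with exact exponents: those of the dilute Bose gas on the sides, and those of the $(d+1)$-dimensional XY model above its upper critical dimension at the tip.

The inequalities (3)–(6) hold in every dimension, but the loop bound requires a very large $d_0$, which we have not estimated. The theorem is expected to hold for all $d\ge4$. It does not cover the superfluid side, or the non-Gaussian tip of the two-dimensional model studied in Ref. [1].
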